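\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\title[Exotic embeddings of every 3-manifold]{Diffeomorphisms of 4-manifolds and exotic embeddings of every 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

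\begin{document}

\begin{abstract}
We prove that every closed oriented 3-manifold has infinitely many exotic embeddings, with diffeomorphic complements, in a connected sum of copies of $\CP$ and $\CPb$. The second Betti number of this sum exceeds the least one allowing any embedding by at most a universal constant. In these 4-manifolds, \emph{every} embedded 3-manifold without a negative definite side is exotically knotted, and its exotic copies cannot even be smoothly isotoped off one another. A single exotic diffeomorphism produces these copies for all embedded 3-manifolds of bounded complexity at once.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, oriented, simply connected smooth 4-manifold, and let $\T(X)\subset\Diff^+(X)$ be the group of diffeomorphisms acting trivially on homology. By Perron and Quinn \cite{Pe,Qu,GGHKP}, the group $\pi_0(\T(X))$ is the kernel of
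\[
\pi_0(\Diff^+(X))\to\pi_0(\Homeo(X)).
\]
Its non-trivial elements are the \emph{exotic diffeomorphisms} of $X$. Ruberman \cite{Ru98} found the first ones, and they are now known to exist even on $S^4$ \cite{KPT}. This paper asks which submanifolds of $X$ they move.

Following Iida, Konno, Mukherjee and Taniguchi \cite{IKMT}, two 3-dimensional submanifolds of $X$ are an \emph{exotic pair} if they are topologically ambient isotopic, are not smoothly isotopic, and have diffeomorphic complements. Those authors found such pairs for $S^3$, for connected sums of elliptic 3-manifolds, and for a finite list of small hyperbolic 3-manifolds. They left open the following two problems \cite[Section 7]{IKMT}.

\begin{ques}\label{q:main}
Does every closed, connected, oriented 3-manifold have exotic embeddings in some closed 4-manifold? How small can the second Betti number of the 4-manifold be?
\end{ques}

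Their method shows that a diffeomorphism preserving a suitable 3-manifold $Y\subset X$ has vanishing families Seiberg--Witten invariants. Three things stand in the way of extending it.
\begin{itemize}
\item It requires a metric on $Y$ with no irreducible monopoles. Without this the vanishing statement is false: a diffeomorphism with non-zero invariants can be supported on one side of $Y$ (see \cite{KMPW}).
\item A diffeomorphism preserving $Y$ may restrict to a complicated mapping class of $Y$. In \cite{IKMT} this is controlled using the Smale conjecture for hyperbolic manifolds and the connectedness of spaces of positive scalar curvature metrics.
\item The 4-manifold and the diffeomorphism are built around $Y$. The method does not address an arbitrary embedding given in advance.
\end{itemize}
We avoid all three by doing no analysis on $Y$. We use one surface on each side of $Y$, together with the action of the diffeomorphism group on spin$^c$ structures.

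\subsection{Exotic codimension-1 submanifolds}

A \emph{hypersurface} will mean a closed, connected, smooth 3-dimensional submanifold $Y\subset X$. Since $X$ is simply connected, $Y$ separates it into two \emph{sides}. A \emph{surface} will mean a closed, connected, oriented, smoothly embedded one.

\begin{defn}
A surface $\Sigma\subset X$ is \emph{non-negative} if $[\Sigma]\ne0$ in $H_2(X;\Z)$ and $\Sigma\cdot\Sigma\ge0$. A hypersurface is \emph{essential} if the interior of each side contains a non-negative surface. Its \emph{width} is the least $g$ for which both surfaces can be taken of genus at most $g$.

A hypersurface $Y$ is \emph{strongly exotic} if there is $f\in\T(X)$ such that, for all integers $k\ne l$, no smooth isotopy makes $f^k(Y)$ disjoint from $f^l(Y)$.
\end{defn}

For a side $W$, let $V(W)$ be the image of $H_2(W;\Z)$ in $H_2(X;\Z)$. Every class in $H_2(W;\Z)$ is represented by a surface. Hence $Y$ is essential exactly when neither lattice $V(W)$ is negative definite, where the zero lattice counts as definite of both signs. For example, $Y$ is essential if both sides have $b^+>0$.

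A hypersurface is isotopic to a disjoint parallel copy of itself. So if $Y$ is strongly exotic, then any two of the $f^k(Y)$ are an exotic pair, and they can be made disjoint by a topological isotopy but not by a smooth one.

Let $e(Y)$ be the least $p+q$ such that $Y$ embeds smoothly in $p\CP\#q\CPb$. This number is finite. Our first theorem answers the first part of Question~\ref{q:main}. For these 4-manifolds it also answers the second part, up to an additive constant.

\begin{thm}\label{thm:every}
There is a constant $C$ with the following property. Every closed, connected, oriented 3-manifold $Y$ embeds as a strongly exotic hypersurface in some $X=a\CP\#b\CPb$ with
\[
b_2(X)\le e(Y)+C.
\]
\end{thm}

No special embedding is needed for this. It follows from a statement about all embeddings in the following class of 4-manifolds.

\begin{defn}\label{def:adm}
We call $X$ \emph{admissible} if $X\cong X_0\#(S^2\times S^2)$, where $X_0$ is closed, simply connected and indefinite, $b^+(X_0)\ge3$, and $X_0$ has a spin$^c$ structure of formal dimension $0$ with $c_1\ne0$ and odd Seiberg--Witten invariant.
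\end{defn}

\begin{thm}\label{thm:ubiq}
In an admissible 4-manifold, every essential hypersurface is strongly exotic.
\end{thm}

Admissible manifolds include $2n\CP\#m\CPb$ for $n\ge2$ and $m\ge10n+1$. They also include $a\CP\#b\CPb$ for even $a$ and $b\ge a\ge a_0$, where $a_0$ is a universal constant (Proposition~\ref{prop:examples}). When the signature is zero we can use both orientations.

\begin{cor}\label{cor:sigzero}
Let $a\ge a_0$ be even. A hypersurface in $a\CP\#a\CPb$ with sides $W^1,W^2$ is strongly exotic, except possibly when one of the $V(W^i)$ is zero, or when one is positive definite and the other is negative definite.
\end{cor}

\begin{rem}
Some hypothesis is necessary. By the disc theorem, every element of $\T(X)$ fixes the isotopy class of a hypersurface contained in a 4-ball.
\end{rem}

\begin{rem}
Exotic embeddings of particular families of 3-manifolds have been constructed by Baraglia \cite{Ba1}, Auckly--Ruberman \cite{AR}, Konno--Mukherjee--Taniguchi \cite{KMT} and Nersisyan \cite{Ne}; see also \cite{CF} for recent work on homology spheres. Some of those examples lie in $S^4$, which our method does not reach. We know of no earlier result that covers all 3-manifolds, or all essential hypersurfaces of a given 4-manifold.
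\end{rem}

\subsection{Exotic diffeomorphisms that move everything}

A pseudo-Anosov map of a surface has no periodic curve, and its high powers move every curve far in the curve complex. We prove a 4-dimensional statement of this kind for diffeomorphisms that are topologically isotopic to the identity.

A \emph{chain of length $n\ge1$} from a submanifold $A$ to a submanifold $B$ is a sequence of submanifolds $A=A_0,A_1,\dots,A_n$ such that $A_{i-1}\cap A_i=\emptyset$ for each $i$ and $A_n$ is smoothly isotopic to $B$.

\begin{thm}\label{thm:uniform}
Let $X$ be admissible, and let $g\ge0$ and $N\ge1$. There is $f\in\T(X)$ such that the following hold for every $k\ne0$.
\begin{itemize}
\item[(i)] There is no chain of length at most $N$, consisting of non-negative surfaces of genus at most $g$, from any surface $\Sigma$ to $f^k(\Sigma)$.
\item[(ii)] There is no chain of length at most $N$, consisting of essential hypersurfaces of width at most $g$, from any hypersurface $Y$ to $f^k(Y)$.
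\item[(iii)] $f^k$ is not isotopic to a product of $N$ elements of $\T(X)$ each of which preserves some essential hypersurface of width at most $g$.
\end{itemize}
\end{thm}

The diffeomorphism $f$ is chosen before $\Sigma$ and $Y$. Form the graph whose vertices are the isotopy classes of essential hypersurfaces of width at most $g$, with edges recording disjointness. By (ii), every $\T(X)$-orbit in this graph has infinite diameter, although it lies in one topological isotopy class. (We do not claim that the graph is connected.) Part (i) has the following consequence.

\begin{cor}\label{cor:int}
Let $\Sigma,\Sigma'$ be disjoint non-negative surfaces in an admissible $X$. For every $M\ge1$ there is $f\in\T(X)$ such that each surface smoothly isotopic to $f(\Sigma')$ and transverse to $\Sigma$ meets $\Sigma$ in more than $M$ points.
\end{cor}

\subsection{The method}

Ruberman's invariant assigns to $f\in\T(X)$ an integer-valued function $FSW(f,\cdot)$ on a set of characteristic classes. We show that a chain from a submanifold to its image under $f$ confines the support of this function to a bounded number of affine hyperplanes. We then use Borel's density theorem to construct $f$ whose support lies in no such union.

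Several ingredients are due to others. The curvature estimate is that of Kronheimer and Mrowka \cite{KM}. Baraglia \cite{Ba1} proved the adjunction inequality for a diffeomorphism preserving one surface, and Auckly \cite{Au} used large basic classes to bound stabilization distances between surfaces. The idea of organizing the surfaces that violate the adjunction inequality by disjointness, and stretching along several at once, is Konno's \cite{Ko}. Theorem~\ref{thm:van} below is in substance the degree-zero part of his construction, and we prove it in the form that we need. The diffeomorphism of Lemma~\ref{lem:seed} follows \cite{Ru01,BK,Ba2}. What is new here is the application to arbitrary hypersurfaces, and the density argument that makes it uniform.

\medskip
\noindent\textit{Organization:} Section~\ref{sec:inv} recalls the invariant. Section~\ref{sec:van} proves the vanishing results, and Section~\ref{sec:con} constructs diffeomorphisms whose invariants have large support. Section~\ref{sec:proof} proves Theorem~\ref{thm:uniform} and Corollary~\ref{cor:int}. Section~\ref{sec:emb} proves the results on exotic embeddings.

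\section{Families Seiberg--Witten invariants}\label{sec:inv}

We recall the construction of \cite{Ru98,Ru01}; see also \cite{LL}. In this section and the next, $X$ is any closed, oriented, simply connected 4-manifold with $b^+(X)\ge3$. Fix an orientation of $H^+(X)$. We identify spin$^c$ structures with characteristic classes $c\in H^2(X;\Z)$, and we put
\[
d(c)=\frac{c^2-2\chi(X)-3\sigma(X)}4,\qquad \cC(X)=\{c \mid d(c)=-1\}.
\]

\subsection{Definition of the invariant}

A \emph{parameter} is a pair $p=(\gamma,\mu)$ consisting of a metric and a $\gamma$-self-dual 2-form. The space of parameters is contractible. Fix $c\in\cC(X)$. We call $p$ \emph{$c$-empty} if the Seiberg--Witten equations for $c$ and $p$ have no solution, reducible or irreducible. A generic parameter is $c$-empty.

Let $p,q$ be $c$-empty. Over a generic path from $p$ to $q$ the solutions form a finite signed set, whose count we denote by $n_c(p,q)\in\Z$. Reducible solutions occur in codimension $b^+(X)\ge3$, so the count does not depend on the path. It has the following standard properties.
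\begin{itemize}
\item[(a)] $n_c(p,q)+n_c(q,r)=n_c(p,r)$.
\item[(b)] $n_c(p,q)=0$ if $p$ and $q$ are joined by a path of $c$-empty parameters.
\item[(c)] For $\phi\in\Diff^+(X)$ we have $n_{\phi^*c}(\phi^*p,\phi^*q)=\epsilon(\phi)\,n_c(p,q)$. Here $\epsilon(\phi)=\pm1$ records the action of $\phi$ on the orientation of $H^+(X)$.
\end{itemize}

For $f\in\Diff^+(X)$ with $f^*c=c$, set
\[
FSW(f,c)=n_c(p,f^*p).
\]
By (a) and (c), this is independent of the $c$-empty parameter $p$ as an integer if $\epsilon(f)=1$, and modulo $2$ in general. By (b) it depends only on the isotopy class of $f$. Properties (a) and (c) also give
\begin{align}
FSW(ff',c)&=FSW(f,c)+FSW(f',c),\label{eq:add}\\
FSW(\phi^{-1}f\phi,\phi^*c)&=\pm FSW(f,c).\label{eq:conj}
\end{align}
These hold over $\Z$ for $f,f'\in\T(X)$, and modulo $2$ for any $f,f'$ fixing $c$. The \emph{support} of $f\in\T(X)$ is
\[
S(f)=\{c\in\cC(X)\mid FSW(f,c)\ne0\}.
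\]
By \eqref{eq:add}, we have $S(f^k)=S(f)$ for $k\ne0$, and $S(ff')\subset S(f)\cup S(f')$.

\subsection{Connected sum formulas}

We quote two known results. The first is the families blow-up formula \cite{Liu}; see also \cite{Ba1}.

\begin{thm}\label{thm:blowup}
Let $f\in\T(X)$ be the identity on a ball, and form $\hat X=X\#m\CPb$ inside this ball. Let $E_1,\dots,E_m$ be the exceptional spheres and let $\hat f=f\#\id$. For $c\in\cC(X)$ and $\hat c=c+\sum_j\mathrm{PD}[E_j]$, we have $FSW(\hat f,\hat c)=\pm FSW(f,c)$.
\end{thm}

For the second, take the product of reflections of the two factors of $S^2\times S^2$, and isotope it to a diffeomorphism $\rho$ that is the identity on a ball. It acts by $-1$ on $H^2$, so it reverses the orientation of $H^+$.

\begin{thm}[Baraglia--Konno \cite{BK}]\label{thm:glue}
Let $X_0$ be closed and simply connected with $b^+(X_0)\ge2$, and let $c_0$ be a characteristic class on $X_0$ with $d(c_0)=0$. Then on $X_0\#(S^2\times S^2)$,
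\[
FSW(\id\#\rho,(c_0,0))\equiv SW(X_0,c_0)\pmod 2.
\]
\end{thm}

\section{Vanishing results}\label{sec:van}

For a surface $\Sigma$ of genus $g$, put $\chi_-(\Sigma)=\max(0,2g-2)$. We write $c\cdot\Sigma$ for $\langle c,[\Sigma]\rangle$.

\subsection{Chains of surfaces}

\begin{thm}\label{thm:van}
Let $f\in\T(X)$ and $c\in\cC(X)$. Let $\Sigma_0,\dots,\Sigma_n$ be a chain of non-negative surfaces from $\Sigma_0$ to $f(\Sigma_0)$. If
\begin{equation}\label{eq:viol}
|c\cdot\Sigma_i|>\chi_-(\Sigma_i)\qquad\text{for } i=0,\dots,n-1,
\end{equation}
then $FSW(f,c)=0$.
\end{thm}

\begin{proof}
By isotopy extension we may assume that $f(\Sigma_0)=\Sigma_n$. Since $f$ acts trivially on homology, \eqref{eq:viol} holds for $i=n$ as well.

\smallskip
\noindent\emph{Step 1: reduction to self-intersection zero.}
If $n=1$, then $\Sigma_0$ and $\Sigma_1$ are disjoint and homologous up to sign, so both have self-intersection zero. Suppose that $n\ge2$, and put $m_i=\Sigma_i\cdot\Sigma_i$.

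Choose a point $x$ on none of the surfaces. Then $x$ and $f(x)$ both lie in the connected manifold $X\setminus\Sigma_n$. After an isotopy supported there, $f$ is the identity on a ball around $x$ that misses all the surfaces. Blow up $m_0+\dots+m_{n-1}$ points of this ball, and allot $m_i$ of the exceptional spheres to $\Sigma_i$. Let $\hat X,\hat f,\hat c$ be as in Theorem~\ref{thm:blowup}.

Form $\hat\Sigma_0$ by tubing $\Sigma_0$ to its $m_0$ spheres. By general position, the guiding arcs can be chosen to miss $\Sigma_1$, $f^{-1}(\Sigma_{n-1})$ and all the other exceptional spheres. Take the tubes thin, and put $\hat\Sigma_n=\hat f(\hat\Sigma_0)$. Then $\hat\Sigma_0$ misses $\Sigma_1$, the surface $\hat\Sigma_n$ misses $\Sigma_{n-1}$, and both miss the spheres allotted to $\Sigma_1,\dots,\Sigma_{n-1}$.

For $i=1,\dots,n-1$ in turn, form $\hat\Sigma_i$ by tubing $\Sigma_i$ to its $m_i$ spheres. Use arcs that miss $\hat\Sigma_{i-1}$, the other exceptional spheres, and $\Sigma_{i+1}$ (or $\hat\Sigma_n$, when $i=n-1$). In every tubing, orient the exceptional spheres so that
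\[
|\hat c\cdot\hat\Sigma_i|=|c\cdot\Sigma_i|+m_i.
\]
Each $\hat\Sigma_i$ has the genus of $\Sigma_i$ and self-intersection zero, and consecutive ones are disjoint. By Theorem~\ref{thm:blowup}, it is enough to treat this new chain. So we assume from now on that $\Sigma_i\cdot\Sigma_i=0$ for all $i$.

\smallskip
\noindent\emph{Step 2: a path of metrics.}
Choose tubular neighborhoods $\nu_i\cong D^2\times\Sigma_i$ with consecutive ones disjoint and with $\nu_n=f(\nu_0)$. In each, fix a boundary collar
\[
K_i=[0,1]\times S^1\times\Sigma_i.
\]
Give $K_i$ the product metric $dt^2+d\theta^2+h_i$, where $S^1$ has length $1$ and $h_i$ has constant curvature and area $1$. For $i=n$, take the collar and metric transported from $K_0$ by $f$. Call a metric on $X$ \emph{$i$-standard} if it restricts to this metric on $K_i$.

Fix a function $\beta\ge0$ supported in $(0,1)$ with integral $1$. For an $i$-standard metric $\gamma$ and $L\ge0$, define $\gamma[i;L]$ by replacing $dt^2$ with $(1+L\beta(t))^2dt^2$ on $K_i$. In this metric $K_i$ is a product cylinder of length $1+L$.

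Choose a $0$-standard metric $\gamma_0$, and put $\gamma_{n+1}=f_*\gamma_0$, which is $n$-standard. For $1\le i\le n$, choose $\gamma_i$ to be both $(i-1)$-standard and $i$-standard. This is possible because $K_{i-1}\cap K_i=\emptyset$. For $0\le i\le n$ and $u\in[0,1]$, the metric $\gamma_{i,u}=(1-u)\gamma_i+u\gamma_{i+1}$ is $i$-standard.

Fix $L$, and concatenate paths of the following two kinds.
\begin{itemize}
\item For $0\le i\le n$, the path $u\mapsto\gamma_{i,u}[i;L]$ runs from $\gamma_i[i;L]$ to $\gamma_{i+1}[i;L]$.
\item For $1\le i\le n$, pass from $\gamma_i[i-1;L]$ to $\gamma_i[i;L]$ by first stretching $K_i$ from $0$ to $L$, and then shrinking $K_{i-1}$ from $L$ to $0$.
\end{itemize}
The result is a path from $\gamma_0[0;L]$ to $\gamma_{n+1}[n;L]=f_*(\gamma_0[0;L])$. At each of its points, one collar is stretched by $L$, and at most one further, disjoint, collar is stretched by an amount in $[0,L]$. Outside the stretched collars, the metric is one of the $\gamma_{i,u}$. These form a compact family independent of $L$.

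\smallskip
\noindent\emph{Step 3: the path is $c$-empty for large $L$.}
Consider a solution of the unperturbed equations for a metric on the path. Let $F$ be the curvature of the determinant line, let $s$ be the scalar curvature, and put $s_-=\max(0,-s)$. The Weitzenb\"ock formula gives $\|F^+\|_{L^2}^2\le\frac18\|s_-\|^2_{L^2}$, which also holds for reducible solutions. Chern--Weil theory gives $\|F^+\|^2_{L^2}-\|F^-\|^2_{L^2}=4\pi^2c^2$. Hence, as in \cite{KM},
\begin{equation}\label{eq:energy}
\int_X\Big(|F|^2-\frac14s_-^2\Big)\le-4\pi^2c^2.
\end{equation}

Suppose that $K_j$ is stretched by $L_j$. On $K_j$ we have $s_-=4\pi\chi_-(\Sigma_j)$. On each slice $\{(t,\theta)\}\times\Sigma_j$, the Cauchy--Schwarz inequality gives $\int|F|^2\ge4\pi^2(c\cdot\Sigma_j)^2$. By \eqref{eq:viol}, the contribution of $K_j$ to the left side of \eqref{eq:energy} is therefore at least
\[
4\pi^2(1+L_j)\big((c\cdot\Sigma_j)^2-\chi_-(\Sigma_j)^2\big)\ \ge\ 4\pi^2(1+L_j).
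\]
The complement of the stretched collars contributes at least $-C'$, where $C'$ is independent of $L$. Thus $4\pi^2L\le C'-4\pi^2c^2$, which fails for large $L$.

For such $L$, the parameter $p=(\gamma_0[0;L],0)$ is joined to $f_*p=(f^{-1})^*p$ by a path of $c$-empty parameters. By (b), $FSW(f^{-1},c)=0$. By \eqref{eq:add}, $FSW(f,c)=0$.
\end{proof}

\subsection{Chains of hypersurfaces}

Put $w_g=\max(0,2g-2)$. A \emph{$g$-slab} is a set
\[
\{c\in H^2(X;\Z)\ :\ |\langle c,x\rangle|\le w_g\},\qquad 0\ne x\in H_2(X;\Z).
\]
It lies in a union of $2w_g+1$ affine hyperplanes.

\begin{prop}\label{prop:slabs}
Let $f\in\T(X)$.
\begin{itemize}
\item[(i)] Suppose that some $\Sigma$ is joined to $f(\Sigma)$ by a chain of length $n$ of non-negative surfaces of genus at most $g$. Then $S(f)$ is covered by $n$ $g$-slabs.
\item[(ii)] Suppose that some $Y$ is joined to $f(Y)$ by a chain of length $n$ of essential hypersurfaces of width at most $g$. Then $S(f)$ is covered by $2n$ $g$-slabs.
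\end{itemize}
\end{prop}

\begin{proof}
For (i), take the slabs of $[\Sigma_0],\dots,[\Sigma_{n-1}]$ and apply Theorem~\ref{thm:van}.

For (ii), let $Y_0,\dots,Y_n$ be the chain, and isotope $f$ so that $f(Y_0)=Y_n$. For $0\le j<n$, choose non-negative surfaces $\Sigma_j^1,\Sigma_j^2$ of genus at most $g$ in the interiors of the two sides of $Y_j$. Put $\Sigma_n^a=f(\Sigma_0^a)$ for $a=1,2$. These lie in the two sides of $Y_n$.

Consider the graph on the labels $(j,a)$ in which two labels are adjacent if their surfaces are disjoint. We claim that it is connected. Clearly $(j,1)$ is adjacent to $(j,2)$. The connected hypersurface $Y_j$ lies in one side of $Y_{j-1}$. The other side of $Y_{j-1}$ is connected and misses $Y_j$, so it is disjoint from one side of $Y_j$. Hence some $(j-1,a)$ is adjacent to some $(j,b)$, which proves the claim.

A path from $(0,1)$ to $(n,1)$ in this graph is a chain of non-negative surfaces from $\Sigma_0^1$ to $f(\Sigma_0^1)$. Suppose that $c$ lies outside the slabs of the $2n$ classes $[\Sigma_j^a]$ with $j<n$. Since $[\Sigma_n^a]=[\Sigma_0^a]$, every surface in the chain then satisfies \eqref{eq:viol}. Theorem~\ref{thm:van} gives $c\notin S(f)$.
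\end{proof}

The proof uses nothing about the topology of $Y$, or about the restriction of $f$ to $Y$.

\section{Construction of diffeomorphisms with large support}\label{sec:con}

\subsection{Orbits in indefinite lattices}

\begin{lem}\label{lem:dense}
Let $\Lambda$ be an indefinite unimodular lattice of rank at least $4$. Let $\cO$ be the $\Aut(\Lambda)$-orbit of a non-zero vector $c$. For every $D$, there is a finite set $\mathcal F\subset\cO$ that is not contained in any union of $D$ affine hyperplanes of $\Lambda\otimes\C$. In particular, $\cO$ is infinite.
\end{lem}

\begin{proof}
Put $G=SO(\Lambda\otimes\C)$. The group $SO(\Lambda\otimes\mathbb R)$ is semisimple with no compact factor. By Borel's density theorem \cite{Bo}, $\Aut(\Lambda)\cap G$ is Zariski dense in $G$. So a polynomial that vanishes on $\cO$ vanishes on $Gc$.

The polynomials of degree at most $D$ form a finite-dimensional vector space. Choose a finite set $\mathcal F\subset\cO$ such that the evaluations at points of $\mathcal F$ span the same subspace of the dual space as the evaluations at all points of $\cO$. Then a polynomial of degree at most $D$ that vanishes on $\mathcal F$ vanishes on $\cO$.

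Suppose that $\mathcal F$ lies in a union of $D$ affine hyperplanes. The product of their equations then vanishes on $Gc$. Since $G$ is connected, $Gc$ is irreducible, so it lies in one of the hyperplanes. The differences of points of $Gc$ therefore span a proper $G$-invariant subspace. The representation of $G$ on $\Lambda\otimes\C$ is irreducible, so this subspace is zero. Thus $G$ fixes $c$, which forces $c=0$, a contradiction.
\end{proof}

\subsection{Non-vanishing results}

Let $X=X_0\#(S^2\times S^2)$ be admissible. We use Wall's theorem \cite{Wa}: if $X_0$ is closed, simply connected and indefinite, then every automorphism of the lattice $H^2(X_0\#(S^2\times S^2);\Z)$ is induced by an orientation-preserving diffeomorphism.

\begin{lem}\label{lem:seed}
There are $f_0\in\T(X)$ and a non-zero class $c_*\in S(f_0)$.
\end{lem}

\begin{proof}
Let $c_0\ne0$ be the class on $X_0$ given by Definition~\ref{def:adm}. The manifold $X_0$ has finitely many basic classes, and the orbit of $c_0$ is infinite by Lemma~\ref{lem:dense}. So there is an automorphism $A$ of $H^2(X_0;\Z)$ with $SW(X_0,Ac_0)=0$. By Wall's theorem, some $\phi\in\Diff^+(X)$ has $\phi^*=A\oplus\id$. Put
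\[
r=\id\#\rho,\qquad f_0=r^{-1}\phi^{-1}r\phi,\qquad c_*=(Ac_0,0)=\phi^*(c_0,0).
\]
The maps $\phi^*$ and $r^*=\id\oplus(-\id)$ commute, so $f_0\in\T(X)$. Both $r$ and $\phi^{-1}r\phi$ fix $c_*\in\cC(X)$. By \eqref{eq:add}, \eqref{eq:conj} and Theorem~\ref{thm:glue}, we have modulo $2$
\begin{align*}
FSW(f_0,c_*)&\equiv FSW(r,(Ac_0,0))+FSW(r,(c_0,0))\\
&\equiv SW(X_0,Ac_0)+SW(X_0,c_0)\equiv1.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:large}
For all $g$ and $m$, there is $f\in\T(X)$ such that $S(f)$ is not covered by $m$ $g$-slabs.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:dense} to $\Lambda=H^2(X;\Z)$ and $c_*$, with $D=m(2w_g+1)$. This gives a finite subset $\mathcal F=\{c_1,\dots,c_l\}$ of the orbit of $c_*$ that is not covered by $m$ $g$-slabs. It suffices to find $f$ with $\mathcal F\subset S(f)$.

By Wall's theorem, $c_i=\phi_i^*c_*$ for some $\phi_i\in\Diff^+(X)$. Put $f_i=\phi_i^{-1}f_0\phi_i\in\T(X)$. Then $FSW(f_i,c_i)\ne0$ by \eqref{eq:conj}. For $t=(t_1,\dots,t_l)\in\Z^l$, let $f=f_1^{t_1}\cdots f_l^{t_l}$. By \eqref{eq:add},
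\[
FSW(f,c_j)=\sum_{i=1}^l t_i\,FSW(f_i,c_j).
\]
For each $j$ this is a non-zero linear form in $t$, because the coefficient of $t_j$ is non-zero. Finitely many proper linear subspaces cannot cover $\Z^l$. So for some $t$ all $l$ of these forms are non-zero, and then $\mathcal F\subset S(f)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:uniform}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
By Proposition~\ref{prop:large}, choose $f\in\T(X)$ such that $S(f)$ is not covered by $2N$ $g$-slabs. For $k\ne0$ we have $S(f^k)=S(f)$. Parts (i) and (ii) now follow from Proposition~\ref{prop:slabs}, applied to $f^k$.

For (iii), suppose that $h\in\T(X)$ preserves an essential hypersurface $Y$ of width at most $g$. Then $Y$ and a parallel copy form a chain of length $1$ from $Y$ to $h(Y)$. So $S(h)$ is covered by two $g$-slabs. The support of a product of $N$ such elements is covered by $2N$ $g$-slabs, and hence is not $S(f^k)$.
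\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
Let $g$ be $M$ plus the larger of the genera of $\Sigma$ and $\Sigma'$. Take $f$ from Theorem~\ref{thm:uniform} with this $g$ and $N=2$. Suppose that the conclusion fails. Then some $h$ isotopic to $f$ has $h(\Sigma')$ transverse to $\Sigma$ with at most $M$ intersection points. After a small perturbation of $h$, the surface $h(\Sigma)$ is transverse to $\Sigma$ too.

We have $\Sigma\cdot h(\Sigma')=\Sigma\cdot\Sigma'=0$, so the points of $\Sigma\cap h(\Sigma')$ can be grouped in pairs of opposite sign. Join the pairs by disjoint arcs in $\Sigma$ that miss the finite set $\Sigma\cap h(\Sigma)$. Adding thin tubes to $h(\Sigma')$ along these arcs gives a surface $\Sigma''$ of genus at most $g$. It is homologous to $\Sigma'$ and disjoint from both $\Sigma$ and $h(\Sigma)$. So $\Sigma,\Sigma'',h(\Sigma)$ is a chain of length $2$ from $\Sigma$ to $f(\Sigma)$. This contradicts Theorem~\ref{thm:uniform}(i).
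\end{proof}

\section{Exotic embeddings of 3-manifolds}\label{sec:emb}

\subsection{Admissible 4-manifolds}

A closed simply connected 4-manifold $M$ is \emph{almost completely decomposable} if $M\#\CP$ is diffeomorphic to a connected sum of copies of $\CP$ and $\CPb$. The elliptic surfaces $E(n)$ have this property \cite{Mo}. To get signature near zero, we use the following geography theorem. Here $\chi_h=(\chi+\sigma)/4$ and $c_1^2=2\chi+3\sigma$.

\begin{thm}[Braungardt--Kotschick \cite{BrK}]\label{thm:geo}
For every $\varepsilon>0$ there is a constant $c(\varepsilon)$ with the following property. Every pair of positive integers $(x,y)$ with $y\le(9-\varepsilon)x-c(\varepsilon)$ is the pair $(\chi_h,c_1^2)$ of a closed, simply connected, almost completely decomposable symplectic 4-manifold.
\end{thm}

\begin{prop}\label{prop:examples}
The following manifolds are admissible.
\begin{itemize}
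\item[(i)] $X_0\#(S^2\times S^2)$, where $X_0$ is closed, simply connected, indefinite and symplectic, with $b^+>1$ and $c_1\ne0$.
\item[(ii)] $2n\CP\#m\CPb$, for $n\ge2$ and $m\ge10n+1$.
\item[(iii)] $a\CP\#b\CPb$, for even $a$ and $b\ge a\ge a_0$, where $a_0$ is a universal constant.
\end{itemize}
\end{prop}

\begin{proof}
In (i), $b^+(X_0)$ is odd, hence at least $3$. The canonical spin$^c$ structure has formal dimension $0$, and its invariant is $\pm1$ by Taubes \cite{Ta}.

Now let $M$ be simply connected, symplectic and almost completely decomposable, with $b^+(M)>1$. For $k\ge1$, the blow-up $X_0=M\#k\CPb$ satisfies the hypotheses of (i). It is not spin, so by \cite{Wa},
\[
X_0\#(S^2\times S^2)\cong X_0\#\CP\#\CPb\cong(b^+(M)+1)\,\CP\#(b^-(M)+k+1)\,\CPb.
\]
For (ii), take $M=E(n)$, which has $b^+=2n-1$ and $b^-=10n-1$. For (iii), apply Theorem~\ref{thm:geo} with $\varepsilon=1/2$ and $(x,y)=(a/2,\,4a+1)$. This is allowed for all large even $a$. The resulting $M$ has $b^+=a-1$ and $b^-=a-2$, and we take $k=b-a+1$.
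\end{proof}

\subsection{Results on exotic embeddings}

\begin{proof}[Proof of Theorem~\ref{thm:ubiq}]
Let $Y$ be essential of width $g$. Take $f$ from Theorem~\ref{thm:uniform} with this $g$ and $N=1$. Suppose that $f^k(Y)$ can be smoothly isotoped off $f^l(Y)$, with $k\ne l$. Applying $f^{-l}$, we find a hypersurface $Y_1$ disjoint from $Y$ and isotopic to $f^{k-l}(Y)$. It is the image of $Y$ under an orientation-preserving diffeomorphism, so it is essential of width $g$. Then $Y,Y_1$ is a chain of length $1$ from $Y$ to $f^{k-l}(Y)$, contradicting Theorem~\ref{thm:uniform}(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sigzero}]
The manifold is admissible with either orientation, and being strongly exotic does not depend on the orientation. So Theorem~\ref{thm:ubiq} applies if neither $V(W^i)$ is negative definite, and also if neither is positive definite. In the remaining case, some $V(W^i)$ is negative definite and some $V(W^j)$ is positive definite. If $i=j$ this lattice is zero, and if $i\ne j$ we have the other exception.
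\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
By the Lickorish--Wallace theorem, $Y$ bounds a 4-manifold with one 0-handle and otherwise only 2-handles. Its double contains $Y$ and is a connected sum of $S^2$-bundles over $S^2$ \cite{GS}. After a connected sum with $\CP$, the double becomes a connected sum of copies of $\CP$ and $\CPb$. So $e(Y)$ is finite.

Embed $Y$ in $p\CP\#q\CPb$ with $p+q=e(Y)$. Reversing the orientation of the 4-manifold if necessary, assume that $p\le q$. Let $a$ be the least even integer with $a\ge\max(a_0,p+2)$, and let $b=\max(a,q)$. Away from $Y$, take the connected sum with $a-p$ copies of $\CP$ and $b-q$ copies of $\CPb$, placing at least one $\CP$ on each side of $Y$. Then $Y$ is an essential hypersurface in $X=a\CP\#b\CPb$.

By Proposition~\ref{prop:examples}(iii), $X$ is admissible. So $Y$ is strongly exotic by Theorem~\ref{thm:ubiq}. Finally, $a\le p+a_0+3$ and $b\le q+a_0+3$, so $b_2(X)\le e(Y)+2a_0+6$.
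\end{proof}

\begin{rem}
Theorem~\ref{thm:geo} is used only for the additive bound and for Corollary~\ref{cor:sigzero}. Using Proposition~\ref{prop:examples}(ii) instead, the same proof makes $Y$ strongly exotic in $2n\CP\#m\CPb$ whenever $2n\ge\max(4,p+2)$ and $m\ge\max(q,10n+1)$.

For a small example, let $X_0$ be the symplectic manifold homeomorphic to $3\CP\#4\CPb$ of Akhmedov and Park \cite{AP}. The connected-sum sphere in $X_0\#(S^2\times S^2)$ is then strongly exotic. This manifold has $b_2=9$, while the example of exotic 3-spheres in \cite{IKMT} has $b_2=25$.
\end{rem}

Our results have definite limits. The invariant requires $b^+(X)$ to be even, and the construction uses an $S^2\times S^2$ summand. So nothing here applies to $S^4$, $\CP$ or $K3$. The proof also gives no information about a side on which the form is negative definite. This leaves the following question.

\begin{ques}
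Let $X$ be admissible, and let $Y\subset X$ be a hypersurface for which both lattices $V(W^i)$ are non-zero. Must $Y$ be strongly exotic?
\end{ques}

\end{document}
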